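\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bC{\mathbb C}\def\bD{\mathbb D}\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\cD{\mathcal D}\def\cG{\mathcal G}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cS{\mathcal S}
\def\fk{\mathfrak k}\def\fn{\mathfrak n}\def\fu{\mathfrak u}
\def\fv{\mathfrak v}\def\fw{\mathfrak w}\def\fz{\mathfrak z}
\def\sM{\mathsf M}
\def\lan{\langle}\def\ran{\rangle}
\def\inv{^{-1}}\def\trans{\,{}^t\!}
\def\ph{\varphi}
\newcommand{\mo}{\mathbin{\#}}

\begin{document}

\title[Schwartz functions on nilpotent Gelfand pairs]
{Spherical transforms of Schwartz functions\\ on nilpotent Gelfand pairs.\\ A proof without classification}
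\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(N,K)$ be a nilpotent Gelfand pair, with its Gelfand spectrum embedded in $\bR^d$ by the eigenvalues of $d$ generators of $\bD(N)^K$. Fischer, Ricci and Yakimova showed that, when $K$ is irreducible on $\fn/[\fn,\fn]$, the spherical transform is an isomorphism of $\cS(N)^K$ onto the space of restrictions to the spectrum of functions in $\cS(\bR^d)$. Their proof goes through Vinberg's classification.

We give a short proof by a single induction on dimension. It needs no classification, no explicit invariants and no previously known nonabelian case. Irreducibility is never used, so the theorem holds for all nilpotent Gelfand pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout this paper $N$ is a connected and simply connected nilpotent Lie group with Lie algebra $\fn$, and $K$ is a compact subgroup of ${\rm Aut}(N)$. One calls $(N,K)$ a {\it nilpotent Gelfand pair} when the algebra $\bD(N)^K$ of differential operators commuting with $K$ and with left translations is commutative. This forces $N$ to have step at most two \cite{BJR}.

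A {\it spherical function} is a $K$-invariant joint eigenfunction $\ph$ of $\bD(N)^K$, equal to $1$ at the identity. Fix formally self-adjoint generators $\cD=(D_1,\dots,D_d)$ of $\bD(N)^K$. The $d$-tuples $\xi(\ph)$ of eigenvalues of the bounded spherical functions fill a closed set $\Sigma_\cD\subset\bR^d$, a copy of the Gelfand spectrum \cite{FeRu}. The {\it spherical transform} is the injective map
$$
\cG:L^1(N)^K\longrightarrow C_0(\Sigma_\cD)\ ,\qquad \cG F\big(\xi(\ph)\big)=\int_NF(n)\ph(n\inv)\,dn\ .
$$
Write $\cS(\Sigma_\cD)$ for the quotient of $\cS(\bR^d)$ by the functions vanishing on $\Sigma_\cD$. The following property was conjectured for all pairs in \cite{FR,FRY1}:
\begin{equation*}
\text{\it $\cG$ is an isomorphism of Fr\'echet spaces from $\cS(N)^K$ onto $\cS(\Sigma_\cD)$.}\tag{S}
\end{equation*}
If it holds for one choice of $\cD$, it holds for all \cite[Lemma 3.1]{ADR2}, \cite[Section 3]{FR}.

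Property (S) was established for abelian and Heisenberg groups in \cite{ADR1,ADR2}, and for rank-one actions on the centre in \cite{FR,FRY1}. The main theorem of Fischer, Ricci and Yakimova \cite{FRY3} is that (S) holds under {\it Vinberg's condition}, that is, when $K$ is irreducible on $\fn/[\fn,\fn]$. Their later paper \cite{FRY4} turns the method into a general criterion, conditional on a Hadamard-type formula, and applies it to six of the families in Vinberg's list \cite{V}.

We take two results from this literature, both of which are also used in \cite{FRY3,FRY4}. By a {\it Hilbert basis} we mean a finite family of real polynomials generating the algebra of invariant polynomials; it need not be minimal. We identify $\fn^*$ with $\fn$ by an invariant inner product, and attach to a polynomial $p$ on $\fn$ the operator
$$
D_pF(n)=p(-i\nabla_X)_{|_{X=0}}F(n\exp X)\ .
$$
The first result, a consequence of Hulanicki's theorem \cite{Hu}, is the half of (S) that was already known for all pairs.

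\begin{theorem}[{\cite[Proposition 3.3]{FR}}]\label{hulanicki}
Let $(N,K)$ be a nilpotent Gelfand pair, $(\rho_1,\dots,\rho_d)$ a Hilbert basis on $\fn$, and $\cD=(D_{\rho_1},\dots,D_{\rho_d})$. There is a continuous linear map $g\mapsto F_g$ from $\cS(\bR^d)$ to $\cS(N)^K$ such that $\cG F_g=g$ on $\Sigma_\cD$.
\end{theorem}

The second is G.~Schwarz's theorem \cite{S}, in its form for Schwartz functions.

\begin{theorem}[{\cite[Theorem 6.1]{ADR2}}]\label{schwarz}
Let a compact group $K$ act orthogonally on a Euclidean space $V$, with Hilbert basis $\rho=(\rho_1,\dots,\rho_d)$. Then $g\mapsto g\circ\rho$ maps $\cS(\bR^d)$ onto $\cS(V)^K$.
\end{theorem}

From these and from textbook material we deduce the theorem of \cite{FRY3}, without its irreducibility hypothesis.

\begin{theorem}\label{main}
Every nilpotent Gelfand pair has Property {\rm(S)}.
\end{theorem}

The general plan goes back to Astengo, Di Blasio and Ricci \cite{ADR1,ADR2}, who built on work of Geller \cite{G}. One first matches the Taylor series of a function along the most singular part of the spectrum, and then treats the flat remainder by localisation and scaling. Localisation by slices and radialisation is due to \cite{FR,FRY3}. In \cite{FRY3} the Taylor series comes from a Hadamard-type formula which is verified case by case, in \cite{FRY2} for Vinberg's list and then again for those quotient pairs which fall outside the list. We keep the plan and make two changes.

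The first change is to prove more: {\it every equivariant vector-valued Schwartz function on $N$ is a finite sum of terms $D_pF_g$, with $p$ an equivariant polynomial.} The Taylor coefficients of an equivariant function are again equivariant functions. So the Hadamard-type formula becomes an instance of the inductive hypothesis.

The second change is to allow, next to $N$, a Heisenberg factor whose central character is frozen. Near a nonzero central character, the nondegenerate part of the bracket can be moved into this factor, much as in Weinstein's splitting theorem for Poisson manifolds \cite{W}. The dimension of the remaining part then drops at every step, even when $K$ fixes the character. The induction ends with a single Fock space, where the statement is proved by interpolation on a lattice.

Section \ref{sec-general} sets up this framework. Section \ref{sec-fock} is the base of the induction, Sections \ref{sec-taylor} and \ref{sec-slices} are the two halves of the inductive step, and Section \ref{sec-end} puts them together.

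\section{Generalities}\label{sec-general}

We fix a function $\chi\in C_c^\infty(\bR)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The letter $W$ always denotes a finite-dimensional complex $K$-module.

\subsection{Models}\label{models}

We work on the Fourier transform side, where convolution becomes a family of Moyal products.

\begin{definition}
A {\rm model} $\sM=(K;\fw,\fv,\fz)$ consists of a compact Lie group $K$ acting orthogonally on three Euclidean spaces $\fw,\fv,\fz$, possibly zero, together with an invertible $A\in\mathfrak{so}(\fw)$ commuting with $K$ and an equivariant linear map $\zeta\mapsto J_\zeta$ from $\fz$ to $\mathfrak{so}(\fv)$. Its {\rm size} is $\dim\fv+\dim\fz$.
\end{definition}

Put $E=\fw\oplus\fv$, with points $x=(w,v)$, and $B_\zeta=A\oplus J_\zeta$. For smooth functions $a,b$ on $E\times\fz$, one of which is a polynomial in $x$, the Moyal product is the finite sum
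\begin{equation}\label{moyal}
(a\mo b)(x,\zeta)=\exp\Big(-\frac i2\lan B_\zeta\nabla_x,\nabla_{x'}\ran\Big)\,a(x,\zeta)\,b(x',\zeta)\,\Big|_{x'=x}\ .
\end{equation}
It is associative and $K$-equivariant, and it is computed for each $\zeta$ separately. Let $\cP$ and $\cS$ be the spaces of polynomials and of Schwartz functions on $E\times\fz$, and let $\cP_W$, $\cS_W$ be the corresponding spaces of $K$-equivariant $W$-valued functions. We call $\sM$ {\it commutative} if $(\cP^K,\mo)$ is commutative.

A pair $(N,K)$ with $N$ of step at most two has a model with $\fw=0$: take $\fz=[\fn,\fn]$, $\fv=\fz^\perp$ and $\lan J_\zeta v,v'\ran=\lan\zeta,[v,v']\ran$. By the Campbell--Hausdorff formula, $p\mapsto D_p$ is an equivariant isomorphism of $(\cP,\mo)$ onto the algebra of left-invariant differential operators. Hence this model is commutative exactly when $(N,K)$ is a Gelfand pair.

From now on $\sM$ is commutative. We fix a Hilbert basis $\rho=(\rho_1,\dots,\rho_d)$ on $E\times\fz$ and, by Hilbert's finiteness theorem, generators $q_1,\dots,q_r$ of $\cP_W$ as a $\cP^K$-module under the pointwise product. They are always taken homogeneous in each of $w,v,\zeta$; some may be zero. For $P\in\bC[\xi_1,\dots,\xi_d]$, let $P[\rho]$ be the value of $P$ at $\rho$ in the algebra $(\cP^K,\mo)$. Let $\xi_I$ be the set of those variables $\xi_j$ for which $\rho_j(x,0)\equiv0$, and let $I$ be the ideal they generate.

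A function {\it vanishes to order $k$} if its $\zeta$-derivatives of order less than $k$ are zero on $E\times\{0\}$. It is {\it flat} if this holds for all $k$. Orders of vanishing add under $\mo$.

\begin{lemma}\label{generators}
There are integers $n_k\ge0$, tending to infinity, such that every $p\in\cP_W$ vanishing to order $k$ can be written as $\sum_lq_l\mo P_l[\rho]$ with $P_l\in I^{n_k}$. In particular, $\rho$ generates $(\cP^K,\mo)$.
\end{lemma}

\begin{proof}
Let $c\ge1$ bound the $\zeta$-degrees of the $q_l$ and $\rho_j$. Write $p$ as a linear combination of pointwise monomials $q_l\rho^\alpha$, of $\zeta$-degree at least $k$ and of $x$-degree at most that of $p$. Each has at least $k/c-1$ factors $\rho_j$ vanishing at $\zeta=0$. If we replace the pointwise products by $\mo$, the error lies in $\cP_W$, vanishes to order $k$, and has lower $x$-degree. We conclude by induction on that degree.
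\end{proof}

\subsection{Spherical vectors and functional calculus}

A {\it leaf over $\zeta$} is an affine subspace $(x_0+B_\zeta E)\times\{\zeta\}$. The product \eqref{moyal} differentiates only along leaves, and on each leaf it is the usual nondegenerate Moyal product. Let $\pi(a)$ be the Weyl quantisation \cite[Ch.~2]{Fo} of the restriction of $a$ to a given leaf, taken componentwise if $a$ is $W$-valued. (If the leaf is a point, $\pi$ is evaluation there.) Then $\pi(a\mo b)=\pi(a)\pi(b)$ on Schwartz vectors, and real polynomials give symmetric operators. For $a\in\cS$ the operator $\pi(a)$ is bounded, and it is zero only if $a$ vanishes on the leaf.

These notions behave well under linear changes of variables. Suppose that $B'_y$ belongs to a second model with the same $E$, and that $B_\zeta=LB'_y\trans L$ with $L\in{\rm GL}(E)$. Then $L$ maps the leaves over $y$ onto the leaves over $\zeta$. Corresponding leaves can be quantised on the same Hilbert space, and for functions on $E$ we have
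\begin{equation}\label{covariance}
(a\mo b)\circ L=(a\circ L)\mo'(b\circ L)\ ,\qquad \pi(a)=\pi'(a\circ L)\ .
\end{equation}

A {\it spherical vector over $\zeta$} is a nonzero Schwartz vector $e$, in the Hilbert space of a leaf over $\zeta$, which is a joint eigenvector of the $\pi(\rho_j)$. Its eigenvalues form a point $\xi(e)\in\bR^d$. The spherical vectors of a leaf span a dense subspace. Indeed, $\pi(|x|^2)$ is a harmonic oscillator plus a constant, so its eigenspaces are finite-dimensional, consist of Schwartz vectors and span a dense subspace, and the commuting symmetric operators $\pi(\rho_j)$ preserve them. Therefore, for $a\in\cS$, {\it the function $a(\cdot,\zeta)$ is determined by the vectors $\pi(a)e$, with $e$ spherical over $\zeta$.}

\begin{proposition}\label{calculus}
There is a unique continuous linear map $\Phi:\cS(\bR^d)\to\cS^K$ such that
\begin{equation}\label{Phi}
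\pi\big(\Phi(g)\big)e=g\big(\xi(e)\big)\,e
\end{equation}
for all spherical vectors $e$. For the model of a nilpotent Gelfand pair, $\Phi(g)$ is the Euclidean Fourier transform $\widehat{F_g}$ of $F_g\circ\exp$.
\end{proposition}

\begin{proof}
Uniqueness has just been observed. Consider first the model of a pair $(N,K)$. Each leaf carries the unitary representation $\exp X\mapsto\pi(e^{i\lan X,\cdot\ran})$ of $N$, which we also call $\pi$. We have $d\pi(D_p)=\pi(p)$ and $\pi(\widehat F)=\int_NF(n)\pi(n\inv)\,dn$. For $e$ spherical and $e'$ arbitrary, the function
$$
n\longmapsto\int_K\lan\pi(kn)e,e'\ran\,dk
$$
is a bounded $K$-invariant eigenfunction of the $D_{\rho_j}$, with eigenvalues $\xi(e)$. An invariant joint eigenfunction is determined by its eigenvalues and its value at the identity \cite[Ch.~IV, \S2]{He}. So this function equals $\lan e,e'\ran\ph$, where $\ph$ is a bounded spherical function with $\xi(\ph)=\xi(e)$. It follows that $\pi(\widehat F)e=\cG F(\xi(e))\,e$ for $F\in\cS(N)^K$, and $\Phi(g)=\widehat{F_g}$ satisfies \eqref{Phi}.

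For a general model, consider the model $(K;0,E,\bR\oplus\fz)$ given by the matrices $\lambda A\oplus J_\zeta$. It comes from a group of step at most two, with Lie algebra $E\oplus\bR\oplus\fz$. Its invariant polynomials commute where $\lambda>0$, by \eqref{covariance} with $L(w,v)=(\sqrt\lambda\,w,v)$. Commutators are polynomials, so they vanish everywhere. We thus have a nilpotent Gelfand pair, with Hilbert basis $(\lambda,\rho)$. Apply the first case to $\chi(\lambda)g(\xi)$ and restrict the result to $\lambda=1$.
\end{proof}

Let $\cM_W\subset\cS_W$ be the linear span of the products $p\mo\Phi(g)$, with $p\in\cP_W$ and $g\in\cS(\bR^d)$. By \eqref{Phi}, $P[\rho]\mo\Phi(g)=\Phi(Pg)$. So Lemma \ref{generators} shows that $\cM_W$ is the range of the continuous map
\begin{equation}\label{T}
T:\cS(\bR^d)^r\longrightarrow\cS_W\ ,\qquad T(g_1,\dots,g_r)=\sum_lq_l\mo\Phi(g_l)\ .
\end{equation}
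The statement that we prove by induction on the size is the following.

\begin{theorem}\label{equivariant}
Every commutative model has the property
\begin{equation*}
\cM_W=\cS_W\quad\text{for every $W$ and every choice of $\rho$.}\tag{E}
\end{equation*}
\end{theorem}

\subsection{Three lemmas on Schwartz functions}

The first lemma and its proof are due to Malgrange, cf.~\cite{P}.

\begin{lemma}\label{malgrange}
Let $K$ act orthogonally on $V$. Every equivariant Schwartz function $a:V\to W$ is a finite sum $\sum_lf_lp_l$, where $f_l\in\cS(V)^K$ and the $p_l:V\to W$ are equivariant polynomials.
\end{lemma}

\begin{proof}
Give $W$ an invariant real inner product and let $\sigma$ be a Hilbert basis on $V\times W$. By Theorem \ref{schwarz}, $\lan a(x),u\ran e^{-|u|^2}=g(\sigma(x,u))$ for a real Schwartz function $g$. Taking the gradient in $u$ at $u=0$ gives $a(x)=\sum_l(\partial_lg)(\sigma(x,0))\,\nabla_u\sigma_l(x,0)$.
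\end{proof}

The second is a standard fact about tensor products, cf.~\cite[Ch.~43]{T}.

\begin{lemma}\label{lifting}
Let $T:X\to Y$ be a continuous linear surjection of Fr\'echet spaces. Every Schwartz function $\bR\to Y$ has the form $T\circ g$ for a Schwartz function $g:\bR\to X$.
\end{lemma}

\begin{proof}
Expanding in Hermite functions, we must lift a rapidly decreasing sequence $(y_n)$. As $Y$ is metrisable, there are $m_n\to\infty$ with $(1+n)^{m_n}y_n\to0$. As $T$ is open, $(1+n)^{m_n}y_n=Tx_n$ with $x_n\to0$. The sequence $(1+n)^{-m_n}x_n$ is the required lift.
\end{proof}

The third is a variant of \cite[Lemma 3.1]{ADR2}. Given a real polynomial $Q$ on $\bR^d$, put $\Omega=\{Q>0\}$ and $\varpi=1+|\xi|^2+Q\inv$. A smooth function on $\Omega$ is {\it tempered} if each of its derivatives is $O(\varpi^m)$ for some $m$.

\begin{lemma}\label{substitution}
Let $f:\Omega\to\bC$ and $\Psi:\Omega\to\bR^b$ be tempered, and let $X\subset\Omega$ be a set on which $\varpi$ is bounded by a polynomial in $|\Psi|$. For each $h\in\cS(\bR^b)$ there is $g\in\cS(\bR^d)$ which equals $f\cdot(h\circ\Psi)$ on $X$ and vanishes wherever $f$ does.
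\end{lemma}

\begin{proof}
Put $\Lambda=2+|\Psi|^2$ and choose $m$ with $\varpi\le\Lambda^m$ on $X$. Set $g=f\cdot(h\circ\Psi)\cdot\chi(\varpi/\Lambda^m)$ on $\Omega$. Each derivative of $g$ is $O(\varpi^{m'}\Lambda^{-n})$ for some $m'$ and all $n$, and is supported where $\varpi\le2\Lambda^m$. So it is $O(\varpi^{-n})$ for all $n$, and the extension of $g$ by zero is a Schwartz function.
\end{proof}

\section{Models of size zero}\label{sec-fock}

This section is devoted to the base of the induction.

\begin{proposition}\label{base}
A commutative model with $\fv=\fz=0$ has Property {\rm(E)}.
\end{proposition}

\subsection{The spectrum as a subset of a lattice}

The case $\fw=0$ is trivial. Otherwise, by \eqref{covariance} with $L=(-A^2)^{1/4}$, we may assume that $A^2=-1$. Then $\fw=\bC^n$, with $K$ acting unitarily. There is one leaf, which we quantise on the Fock space \cite[Ch.~1, 2]{Fo}. There $K$ acts by linear substitutions and $\pi$ is equivariant. Moreover $\pi(\cP)$ is the algebra of differential operators with polynomial coefficients on $\bC[z_1,\dots,z_n]$, and $\pi(\cS)$ consists of the operators with a rapidly decreasing matrix in the basis of normalised monomials.

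Every endomorphism of the space of polynomials of degree at most $m$ is the restriction of some $\pi(p)$. If it commutes with $K$, averaging lets us take $p\in\cP^K$. Such endomorphisms therefore commute with each other, and we recover the well-known fact \cite{C,BJR} that
$$
\bC[z]=\bigoplus_\mu V_\mu\ ,
$$
with the $V_\mu$ irreducible and pairwise inequivalent. Each $V_\mu$ consists of homogeneous polynomials of some degree $|\mu|$. Its nonzero elements are spherical vectors, and their eigenvalues $\xi(\mu)$ grow at most polynomially in $|\mu|$. The operators $\pi(a)$ with $a\in\cS^K$ are exactly those which act on the $V_\mu$ by scalars $a_\mu$ decreasing rapidly in $|\mu|$.

In \cite{ADR2}, integrality of eigenvalues is obtained from the classification of multiplicity-free actions. The following weaker statement is enough for us, and it follows from the use of Casimir operators (compare \cite[Section 7]{ADR3}).

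\begin{lemma}\label{lattice}
There is a polynomial map $\Psi:\bR^d\to\bR^b$ such that $\mu\mapsto c(\mu)=\Psi(\xi(\mu))$ is injective, takes values in $\bZ^b$, and has $|\mu|$ as its first component.
\end{lemma}

\begin{proof}
The identity component $K^0$ also acts on $\bC[z]$ without multiplicities \cite{BJLR}. Here is a proof. By Frobenius reciprocity, a $K^0$-type has multiplicity at most $[K:K^0]$. If $h_1,h_2$ were independent highest weight vectors of equal weight, the products $h_1^jh_2^{m-j}$ would be $m+1$ such vectors, which is impossible for large $m$.

By the Harish-Chandra isomorphism, there are central elements $C_1,\dots,C_s$ of the enveloping algebra of $\fk_\bC$ whose eigenvalues on the irreducible representations of $K^0$ are integers and separate these representations. (Take generators of the Weyl group invariants which are rational on the weight lattice, and clear denominators.) Consider the coefficients of the polynomial
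$$
\prod_{\gamma\in K/K^0}\Big(X_0+\sum_{j=1}^sX_j\,{\rm Ad}(\gamma)C_j\Big)
$$
in the indeterminates $X_0,\dots,X_s$. They are $K$-invariant and act on each $V_\mu$ by integers. By unique factorisation these integers determine the $K$-orbit of a $K^0$-type in $V_\mu$. All types in this orbit occur in $V_\mu$, so the integers determine $\mu$.

These coefficients and the Euler operator act on $\bC[z]$ as elements of $\pi(\cP^K)$. By Lemma \ref{generators} their eigenvalues are polynomials in $\xi(\mu)$. The real parts of these polynomials are the components of $\Psi$.
\end{proof}

\subsection{Proof of Proposition \ref{base}}

We first show that
\begin{equation}\label{scalar}
\cS^K=\Phi\big(\cS(\bR^d)\big)\ ,
\end{equation}
interpolating by bump functions as in \cite{ADR1,ADR2}. Given $a\in\cS^K$, put
$$
h(y)=\sum_\mu a_\mu\,\chi\big(9|y-c(\mu)|^2\big)\ .
$$
The terms have disjoint supports and $c(\mu)$ grows polynomially in $|\mu|$. So $h\in\cS(\bR^b)$ and $h(c(\mu))=a_\mu$. Since $|\mu|\le|c(\mu)|$, Lemma \ref{substitution} applies with $Q=f=1$ and $X=\{\xi(\mu)\}$. It gives $g\in\cS(\bR^d)$ with $g(\xi(\mu))=a_\mu$, that is, $a=\Phi(g)$.

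Next let $\cN$ be the span of the products $p\mo a$, with $p\in\cP$ arbitrary and $a\in\cS^K$. We claim that
\begin{equation}\label{right}
a\mo\ell\in\cN\qquad\text{for $a\in\cS^K$ and $\ell\in\cP$ linear.}
\end{equation}
The span of the spaces $\pi(\ell)V_\mu$, as $\ell$ varies, is a quotient of the $K$-module $\fw_\bC\otimes V_\mu$, which has dimension $2n\dim V_\mu$. It is a sum of spaces $V_\nu$ with $|\nu|=|\mu|\pm1$; call these $\nu$ the neighbours of $\mu$. If $\nu$ is a neighbour, then $V_\mu$ embeds in $\fw_\bC\otimes V_\nu$, so $\dim V_\nu\ge\dim V_\mu/2n$. Hence $\mu$ has at most $4n^2$ neighbours. With $\nu,\nu'$ running over them, form the Lagrange polynomial
$$
\sum_\nu a_\nu\prod_{\nu'\ne\nu}\frac{|y-c(\nu')|^2}{|c(\nu)-c(\nu')|^2}=\sum_{|\beta|\le8n^2}b_{\beta,\mu}\,y^\beta\ ,
$$
whose value at $c(\nu)$ is $a_\nu$. The denominators are at least $1$, so $b_{\beta,\mu}$ decreases rapidly in $|\mu|$ and defines an element $b_\beta\in\cS^K$. We have
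$$
a\mo\ell=\sum_{|\beta|\le8n^2}\Psi^\beta[\rho]\mo\ell\mo b_\beta\ ,
$$
because the two sides act in the same way on each $V_\mu$. This proves \eqref{right}.

Thus $\cN$ is stable under left and right $\mo$-multiplication by linear functions. Since $\ell u=\frac12(\ell\mo u+u\mo\ell)$, it is stable under {\it pointwise} multiplication by polynomials. By Lemma \ref{malgrange}, the components of any $a\in\cS_W$ therefore lie in $\cN$. So $a=\sum_lp_l\mo a_l$, with $W$-valued polynomials $p_l$ and $a_l\in\cS^K$. Averaging over $K$ replaces each $p_l$ by an element of $\cP_W$, and then $a\in\cM_W$ by \eqref{scalar}.\qed

\section{Taylor developments}\label{sec-taylor}

Setting $\zeta=0$ in $\sM$ gives a model $\check\sM=(K;\fw,\fv,0)$. It is commutative, and we give it the Hilbert basis $\rho(\cdot,0)$. Its spherical vectors are those of $\sM$ over $0$, so its functional calculus is $\check\Phi(g)=\Phi(g)(\cdot,0)$.

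\begin{proposition}\label{taylor}
Assume that $\check\sM$ has Property {\rm(E)}. Then every $a\in\cS_W$ is the sum of an element of $\cM_W$ and a flat function.
\end{proposition}

\begin{proof}
Suppose that $u\in\cS_W$ vanishes to order $k$. Its Taylor term of degree $k$ in $\zeta$ is an equivariant Schwartz function on $E$ with values in $W\otimes\cP^k(\fz)$, where $\cP^k(\fz)$ is the space of homogeneous polynomials of degree $k$. By (E) for this module, it is a finite sum of products, in $\check\sM$, of equivariant polynomials $p_i$ with functions $\check\Phi(h_i)$. Regard the $p_i$ as elements of $\cP_W$, homogeneous of degree $k$ in $\zeta$. Then $\sum_ip_i\mo\Phi(h_i)$ vanishes to order $k$ and has the same term of degree $k$ as $u$. By Lemma \ref{generators}, this sum lies in $T\big(I^{n_k}\cS(\bR^d)^r\big)$.

Starting from $u=a$ and iterating, we obtain $g_k\in I^{n_k}\cS(\bR^d)^r$ such that, for every $k\ge0$, both $T(g_k)$ and $a-\sum_{j<k}T(g_j)$ vanish to order $k$.

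We sum the $g_k$ by Borel's method. Put $\chi_k=\chi(|\xi_I|^2/\varepsilon_k^2)$. As $\varepsilon_k\to0$, the function $\chi_kg_k$ tends to $0$ in every Schwartz seminorm involving fewer than $n_k$ derivatives. So the $\varepsilon_k$ can be chosen to make $g=\sum_k\chi_kg_k$ converge in $\cS(\bR^d)^r$. The function $(1-\chi_k)g_k$ is divisible, in the Schwartz space, by every power of $|\xi_I|^2$. Hence its image under $T$ is flat, and $T(\chi_kg_k)$ has the same Taylor series at $\zeta=0$ as $T(g_k)$. Since $T$ is continuous, $a-T(g)$ is flat.
\end{proof}

\section{Flat functions: reduction to slices}\label{sec-slices}

In this section $\fz\ne0$, and we prove the second half of the inductive step.

\begin{proposition}\label{flat}
Assume that all commutative models of smaller size than $\sM$ have Property {\rm(E)}. Then every flat function in $\cS_W$ belongs to $\cM_W$.
\end{proposition}

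\subsection{Radialisation}

Let $S$ be the unit sphere of $\fz$. Fix $t\in S$, let $H$ be its stabiliser in $K$, and put
$$
\fz'=(\bR t\oplus\fk\cdot t)^\perp\ ,\qquad\omega(y)=\frac{t+y}{|t+y|}\quad(y\in\fz')\ .
$$
By the slice theorem \cite[Ch.~VI, \S2]{Br}, if $U_1$ is a small open ball about $0$ in $\fz'$, then $(k,y)\mapsto k\omega(y)$ is a diffeomorphism of $K\times_HU_1$ onto an open subset of $S$. Put $U=\frac12U_1$ and $\delta_s(w,v)=(w,\sqrt s\,v)$ for $s>0$. A {\it coefficient} will mean a smooth $K$-invariant function on $\fz\setminus\{0\}$ which is homogeneous of some real degree.

\begin{lemma}\label{radialisation}
Let $\phi:E\times U_1\to W$ be smooth, $H$-equivariant, and polynomial of bounded degree in $x$. There is a finite sum $\phi^{\rm rad}=\sum_lf_lp_l$, with coefficients $f_l$ and $p_l\in\cP_W$, such that
$$
\phi^{\rm rad}\big(\delta_sx,s\omega(y)\big)=\phi(x,y)\qquad(s>0,\ y\in U)\ .
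$$
\end{lemma}

\begin{proof}
View $\phi$ as an $H$-equivariant map from $U_1$ to a finite-dimensional $K$-module of $W$-valued polynomials on $E$. Multiply it by a radial function in $C_c^\infty(U_1)$ equal to $1$ on $U$. The slice theorem turns the product into a smooth $K$-equivariant map on $S$, which we extend to a compactly supported one on $\fz$. Lemma \ref{malgrange} now gives the identity for $s=1$, with $f_l\in C^\infty(S)^K$. We may assume that $p_l$ is homogeneous, of degree $m_l$ in $v$ and $m'_l$ in $\zeta$. Extending $f_l$ homogeneously with degree $-m_l/2-m'_l$ gives the identity for all $s$.
\end{proof}

Since $\sM$ is commutative, {\it any two scalar-valued radialisations commute under $\mo$.}

\subsection{The slice model}

Write $\fv=\fu\oplus\fv'$, where $\fv'=\ker J_t$ and $\fu=J_t\fv$, and let $\Pi$ be the orthogonal projection onto $\fv'$. The polynomials $|v|^2$ and $|\Pi v|^2$ are $H$-invariant. By Lemma \ref{radialisation} they commute at $\zeta=\omega(y)$ for $y\in U$. Their commutator is $-4i\lan J_\zeta v,\Pi v\ran$, so $\Pi J_\zeta$ is skew-symmetric, which means that $\Pi J_\zeta=J_\zeta\Pi$. By linearity, $J_y$ preserves $\fu$ and $\fv'$ for all $y\in\fz'$. We define the {\it slice model} by
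$$
\sM'=(H;\ \fw\oplus\fu,\ \fv',\ \fz')\ ,\qquad A'=A\oplus{J_t}_{|\fu}\ ,\qquad J'_y={J_y}_{|\fv'}\ .
$$
It has the same space $E$ as $\sM$, and its size is smaller. Primes will denote the objects attached to it.

On $\fu$, the map $M_y=J_{\omega(y)}J_t\inv$ satisfies $J_t\trans M_y=M_yJ_t$ and $M_0=1$. After shrinking $U_1$, its square root is defined by the binomial series and satisfies the same relation. Hence $M_y^{1/2}J_t\trans M_y^{1/2}=J_{\omega(y)}$ on $\fu$. On $E=\fw\oplus\fu\oplus\fv'$ put
$$
L_y=1\oplus M_y^{1/2}\oplus|t+y|^{-1/2}\ .
$$
This map depends smoothly and $H$-equivariantly on $y\in U_1$, and
$$
(\delta_sL_y)\,B'_y\trans(\delta_sL_y)=B_{s\omega(y)}\ .
$$
By \eqref{covariance}, the substitution
$$
R_sa(x,y)=a\big(\delta_sL_yx,\,s\omega(y)\big)
$$
carries $\mo$ to $\mo'$, and $\pi(a)=\pi'(R_sa)$ on corresponding leaves over $s\omega(y)$ and $y$.

For $p'\in\cP'_W$, apply Lemma \ref{radialisation} to $p'(L_y\inv x,y)$. We get coefficients $f_l$ and $p_l\in\cP_W$ such that, for all $s>0$,
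\begin{equation}\label{transfer}
p'=R_s\Big(\sum_lf_lp_l\Big)\qquad\text{on }E\times U\ .
\end{equation}
In particular the $\mo'$-commutator of two $H$-invariant polynomials vanishes on $E\times U$, and hence everywhere. So {\it $\sM'$ is commutative}. Fix a Hilbert basis $\rho'=(\rho'_1,\dots,\rho'_{d'})$ for it.

\subsection{Relations between the two spectra}

Choose a real polynomial $Q$ such that $Q(\xi(e))=|\zeta|^2$ whenever $e$ is spherical over $\zeta$. Temperedness refers to this $Q$.

\begin{lemma}\label{spectra}\quad
\begin{enumerate}
\item[\rm(i)] For every coefficient $f$ there is a tempered function $\tilde f$ such that $\tilde f(\xi(e))=f(\zeta)$ whenever $e$ is spherical over $\zeta\ne0$.
\item[\rm(ii)] Every spherical vector $e$ of $\sM$ over $s\omega(y)$, with $s>0$ and $y\in U$, is a spherical vector of $\sM'$ over $y$. There are a tempered map $\Psi:\Omega\to\bR^{d'}$ and constants $C,m$ such that, for all these $e$,
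$$
\xi'(e)=\Psi\big(\xi(e)\big)\ ,\qquad|\xi(e)|\le C\big(s+s\inv+|\xi'(e)|\big)^m\ .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\rho_1,\dots,\rho_k$ be the generators depending only on $\zeta$, with degrees $m_1,\dots,m_k$. They form a Hilbert basis on $\fz$. By Theorem \ref{schwarz}, $f=h(\rho_1,\dots,\rho_k)$ on $S$ for some $h\in\cS(\bR^k)$. If $f$ has degree $\kappa$, take
$$
\tilde f=Q^{\kappa/2}\,h\big(Q^{-m_1/2}\xi_1,\dots,Q^{-m_k/2}\xi_k\big)\ .
$$

(ii) Apply \eqref{transfer} to $\rho'_j$ and write $p_l=P_l[\rho]$. Then $e$ is an eigenvector of $\pi'(\rho'_j)$, and the eigenvalue, which is real, is the value of $\sum_l\tilde f_lP_l$ at $\xi(e)$. Take the real part of this function as $\Psi_j$.

In the other direction, $R_s\rho_j$ is a power of $s$ times $R_1\rho_j$. Cut off $R_1\rho_j$ in $y$, as in the proof of Lemma \ref{radialisation}, and apply Lemma \ref{malgrange} to the action of $H$ on $\fz'$. This gives $R_1\rho_j=\sum_lf'_l(y)P'_l[\rho']$ on $E\times U$, with bounded $f'_l$. Applying both sides to $e$ yields the estimate.
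\end{proof}

\subsection{Proof of Proposition \ref{flat}}

Finitely many of the open sets $K\omega(U)$, for various $t$, cover $S$. Choose coefficients $\theta$ of degree $0$, each with support on $S$ inside one of these sets, whose squares add up to $1$. If $a\in\cS_W$ is flat, then $\theta a$ and $\theta^2a$ are flat elements of $\cS_W$. It suffices to prove that $\theta^2a\in\cM_W$ for one such $t$ and $\theta$.

Parametrise $s\in(0,\infty)$ by $\tau=s-s\inv\in\bR$, and set
$$
b(\tau,x,y)=R_s(\theta a)(x,y)
$$
for $y\in U$. This function is supported, in $y$, in a fixed compact subset of $U$, and we extend it by zero. We claim that $b$ is a Schwartz function on $\bR\times E\times\fz'$. By flatness, every derivative of $\theta a$ is $O\big((|x|+|\zeta|+|\zeta|\inv)^{-n}\big)$ for all $n$. The chain rule only introduces factors bounded by powers of $|x|+s+s\inv$. Finally $|x|\le C(s+s\inv)|\delta_sL_yx|$ and $s+s\inv=\sqrt{\tau^2+4}$. The claim follows.

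So $b$ is a Schwartz function of $\tau$ with values in $\cS'_W$. By hypothesis $\sM'$ has Property (E), so its map \eqref{T} is onto. Lemma \ref{lifting} gives $h_i\in\cS(\bR\times\bR^{d'})$ such that
$$
b(\tau,\cdot)=\sum_iq'_i\mo'\Phi'\big(h_i(\tau,\cdot)\big)\ .
$$
Write $q'_i=R_s\big(\sum_lf_{il}p_{il}\big)$ as in \eqref{transfer}. If $e$ is spherical over $\zeta=s\omega(y)$ with $y\in U$, then by Lemma \ref{spectra}(ii) and \eqref{Phi},
\begin{equation}\label{on-e}
\begin{aligned}
\pi(\theta^2a)e&=\theta(\zeta)\,\pi'\big(b(\tau,\cdot)\big)e\\
&=\sum_{i,l}\theta(\zeta)f_{il}(\zeta)\,h_i\big(\tau,\Psi(\xi(e))\big)\,\pi(p_{il})e\ .
\end{aligned}
\end{equation}

Let $X$ be the set of the points $\xi(e)$ for these $e$. Apply Lemma \ref{substitution} to $h_i$, with the factor $\tilde\theta\tilde f_{il}$ and the map $(Q^{1/2}-Q^{-1/2},\Psi)$. Its hypothesis on $X$ follows from the estimate in Lemma \ref{spectra}(ii). We obtain $g_{il}\in\cS(\bR^d)$, vanishing wherever $\tilde\theta$ does, such that $g_{il}(\xi(e))$ is the scalar in front of $\pi(p_{il})e$ in \eqref{on-e}. Put
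$$
u=\theta^2a-\sum_{i,l}p_{il}\mo\Phi(g_{il})\in\cS_W\ .
$$
By \eqref{on-e}, $u(\cdot,\zeta)=0$ for $\zeta\in\bR_+\omega(U)$, and by equivariance for $\zeta\in\bR_+K\omega(U)$. At any other $\zeta\ne0$ we have $\theta(\zeta)=0$. Then $g_{il}(\xi(e))=0$ for all spherical vectors $e$ over $\zeta$, and again $u(\cdot,\zeta)=0$. By continuity $u=0$, so $\theta^2a\in\cM_W$.\qed

\section{Conclusion of the proof}\label{sec-end}

\begin{proof}[Proof of Theorem \ref{equivariant}]
We argue by induction on the size, for all $K$ and $\fw$ at once. Size zero is Proposition \ref{base}. Let $\sM$ have positive size. If $\fz=0$, replace $\sM$ by $(K;\fw,0,\fv)$, which has the same functions, product, leaves, Hilbert bases and size. So we may assume that $\fz\ne0$. Then $\check\sM$ has smaller size than $\sM$, and Propositions \ref{taylor} and \ref{flat} together give $\cS_W=\cM_W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
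Apply Theorem \ref{equivariant} to the model of $(N,K)$, with $W=\bC$, $r=1$ and $q_1=1$. It says that $\Phi$ maps $\cS(\bR^d)$ onto $\cS^K$. By Proposition \ref{calculus}, the continuous map $g\mapsto F_g$ is then onto $\cS(N)^K$. Since $\cG$ is injective and $\cG F_g=g$ on $\Sigma_\cD$, its kernel consists of the functions vanishing on $\Sigma_\cD$. By the open mapping theorem it induces an isomorphism of $\cS(\Sigma_\cD)$ onto $\cS(N)^K$, whose inverse is $\cG$.
\end{proof}

\end{document}
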